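\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\jY}{\langle Y\rangle}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Disordered Landau Hamiltonian in an electric field]{Absolutely continuous spectrum of the disordered Landau Hamiltonian in a weak electric field}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that an electric field, however weak, delocalizes the two-dimensional Landau Hamiltonian with a smooth bounded random potential of any strength. For alloy-type, periodic and almost periodic potentials the absolutely continuous spectrum is the real line, with infinite multiplicity. If the shape of the impurities is random too, the spectrum is almost surely purely absolutely continuous. The known positive commutator argument requires a field stronger than the force exerted by the potential.

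\bigskip

{\it MSC 2020:} 81Q10, 81V70, 82B44, 47B80.
\end{abstract}

\maketitle

\section{Introduction}

The theory of the integer quantum Hall effect rests on the states localized by impurities, while a Hall measurement is made in an electric field. Whether such states survive in the field is a natural question, which has been discussed even for a single impurity \cite{GM,FK,DKP}. The wave function of the electron solves $i\partial_t\psi=H\psi$, where $H$ acts on $L^2(\R^2)$ as
\begin{equation}\label{H}
H:=H_0+V(x,y),\qquad H_0:=-\frac{\partial^2}{\partial x^2}+\Big(-i\frac{\partial}{\partial y}-Bx\Big)^2+Fx .
\end{equation}
Here $B$ is the magnetic field, $F$ is the electric field, and $V$ is the potential of a crystal or of impurities filling the whole plane.

For $F=0$ and suitable random $V$ the spectrum is pure point near the edges of the Landau bands \cite{CH2,W}. Some transport occurs near each Landau level \cite{GKS}, but no absolutely continuous spectrum is expected. For $V=0$ and $F\neq0$ every state drifts in the $y$ direction. The problem is to find the spectral type when $V$ and $F$ are both present. A weak field does not always destroy localization: the random Kronig-Penney model remains pure point below a critical field \cite{DSS,FL}.

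The answer is known when the field is strong. The coordinate $Y=y+iB^{-1}\partial_x$ of the centre of the cyclotron orbit satisfies
\[
i[H,Y]=B^{-1}(F+V_x),\qquad V_x=\partial V/\partial x ,
\]
so the positive commutator method gives purely absolutely continuous spectrum if $F>\sup|V_x|$. The results on edge states in \cite{MMP,DP,FGW} rely on the same mechanism, with a wall in place of the field.

A good deal is also known when $V$ decays at infinity. Then $H$ can be compared with $H_0$, and one studies the spectral shift \cite{DiP}, the resonances \cite{GM,FK,KY} and the absence of embedded eigenvalues \cite{DKP}.

Neither approach applies to a disordered sample in a weak field. The function $Fx+V$ then has closed level curves with positive density, the commutator has no sign, and $V$ is not relatively compact. To our knowledge not even the existence of absolutely continuous spectrum has been proved in this regime.

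Here we remove every condition relating $F$, $B$ and the size of $V$. We show that the absolutely continuous spectrum is $\R$, with infinite multiplicity (Theorem \ref{T1}), and that for impurities of random shape there is no other spectrum (Theorem \ref{T2}).

The method comes from Sacchetti's construction of the Stark-Wannier resonances of a crystal with infinitely many gaps \cite{S}. There the field acts on each band as a first order operator, and finitely many bands are set aside. The coupling term is bounded but not small. High energy asymptotics and oscillation make it effectively small once it stands between two unperturbed resolvents. We apply this scheme with the Landau levels as bands and with $Y$ as crystal momentum; the corresponding estimate is Theorem \ref{T3}. The analytic distortion of \cite{S} would be $e^{i\theta Y}$. Our potentials are not analytic, so we use an infinitesimal version of it, the commutator with a bounded function of $Y$. This commutator turns out to be positive up to a trace class error.

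Several other ideas are borrowed. The passage from such a commutator to spectral multiplicity follows Kato \cite{K}, Berger and Shaw \cite{BS} and Voiculescu \cite{Vo}; related arguments give absolutely continuous edge spectrum in \cite{ABJ,BW}. The smallness of a random potential on an energy shell was exploited by Bourgain \cite{Bo}. Jak\v si\'c and Last \cite{JL} showed that random rank one couplings expel singular spectrum from the support of the absolutely continuous part. Our substitute for their theorem combines the Fermi golden rule with unique continuation, in the spirit of Agmon, Herbst and Skibsted \cite{AHS}.

The plan is the following.

\S 2 contains the statements.

\S 3 introduces the band representation of $H$ and recalls some local properties.

\S 4 describes the high Landau bands.

\S 5 estimates the coupling term between two energy cut-offs.

\S 6 derives the commutator inequality.

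\S 7 determines the multiplicity and proves Theorem \ref{T1}.

\S 8 excludes the singular spectrum and proves Theorem \ref{T2}.

\subsection*{Notation} Throughout the paper:
\begin{itemize}
\item[-] $r=(x,y)$, $\langle t\rangle=(1+t^2)^{1/2}$, $\one_\Omega$ is the indicator function of $\Omega$, and $|S|$ is the Lebesgue measure of $S\subset\R$;
\item[-] $C_b^3$ is the space of real functions on $\R^2$ whose derivatives of order $0,1,2,3$ are bounded and continuous, and \emph{almost periodic} means a uniform limit of trigonometric polynomials;
\item[-] $\|\cdot\|_2$ is the Hilbert-Schmidt norm, and scalar products are linear in the second argument;
\item[-] $m(E)$ is the multiplicity function of the absolutely continuous part of $H$, and $P_s$ is the projection on the singular subspace, eigenvectors included.
\end{itemize}

\section{Main results}

Let $\Lambda\subset\R^2$ be a lattice. We consider potentials
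\begin{equation}\label{V}
V(r)=V_0(r)+\sum_{j\in\Lambda}v_j(r-j).
\end{equation}

\begin{theorem}\label{T1}
Let $V_0\in C_b^3$ be almost periodic. Let the $v_j$ be independent, identically distributed random functions, supported in a fixed disc $|r|\le\varrho$ and bounded in $C_b^3$ by a fixed constant. Then for any $B>0$ and any $F>0$ the operator (\ref{H}) has almost surely the following properties.
\begin{itemize}
\item[(i)] $m(E)=\infty$ for almost every $E\in\R$. In particular $\sigma_{ac}(H)=\R$.
\item[(ii)] If $P_s\psi=0$, then $\|\one_{[-R,R]}(Y)e^{-itH}\psi\|\to0$ as $t\to\pm\infty$, for every $R>0$.
\item[(iii)] $\jY^{-1}P_s\one_I(H)$ is Hilbert-Schmidt for every bounded interval $I$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{T2}
Assume in addition that
\[
v_j=\sum_{k\ge0}\omega_{j,k}\,u_k ,
\]
where:
\begin{itemize}
\item[(a)] the $u_k$ are supported in $|r|\le\varrho$, $\sum_k\|u_k\|_{C_b^3}<\infty$, $u_0\ge0$, $u_0\not\equiv0$, and the closed span of the $u_k$ in $L^2$ contains $L^2(D')$ for some open disc $D'$;
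\item[(b)] the $\omega_{j,k}\in[-1,1]$ are independent, their laws have no atoms, and the law of $\omega_{j,0}$ is absolutely continuous.
\end{itemize}
Then for any $B>0$ and any $F>0$ the spectrum of $H$ is almost surely purely absolutely continuous.
\end{theorem}

\begin{remark}
Theorem \ref{T1} covers periodic and quasi-periodic potentials ($v_j=0$), with no condition on the magnetic flux or on the orientation of the crystal. It also covers the alloy model $v_j=\omega_ju$ at any disorder and with any bounded distribution, Bernoulli included. Condition (a) holds if the $u_k$ are small multiples of a nonnegative bump function times the monomials. The terms with $k\ge1$ may be as small as we wish.
\end{remark}

\begin{remark}
The proof of Theorem \ref{T2} uses (a) and (b) at one site only, but it does use infinitely many parameters there. For a fixed periodic potential, or for an alloy with a single parameter per site, we do not exclude embedded singular spectrum. In these cases our only information on it is (iii).
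\end{remark}

\section{Preliminary results}

A dilation reduces the problem to $B=1$ and preserves the form of the hypotheses. From now on $B=1$, $F>0$ is fixed and $V\in C_b^3$.

\subsection{Band representation}

Take the Fourier transform in $y$, with dual variable $p$, and use the coordinates $X=p-F/2$ and $\xi=x-X$. This identifies $L^2(\R^2)$ with $L^2(\R,dX)\otimes L^2(\R,d\xi)$. With $Y=i\partial_X$ and $\eta=-i\partial_\xi$ we have
\[
x=X+\xi,\qquad y=Y+\eta,\qquad H_0=\xi^2+\eta^2+FX+F^2/4 .
\]
Let $h_n(\xi)$, $n\ge0$, be the normalized Hermite functions, and let $P_n$ be the projection on $h_n$. We call the range of $1\otimes P_n$ the $n$-th band. The self-adjoint realization of $H_0$ is
\begin{equation}\label{bands}
H_0=\bigoplus_{n\ge0}F(X-X_n)\otimes P_n,\qquad X_n=-\frac{2n+1+F^2/4}{F},
\end{equation}
and $H$ has the same domain. In the spectral representation of $Y$ we have $X=-i\partial_Y$. Thus a bounded function $g(Y)$ with bounded derivative preserves this domain, and $i[H_0,g(Y)]=Fg'(Y)$.

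For real $s$,
\begin{equation}\label{shift}
e^{-isY}H_0e^{isY}=H_0+Fs,\qquad e^{-isY}Ve^{isY}=V(x+s,y).
\end{equation}
Hence $i[V,Y]=V_x$, and by Duhamel's formula $\|[e^{itH},Y]\|\le|t|\,(F+\|V_x\|_\infty)$. It follows that $V$, $(H-z)^{-1}$ for $\Im z\neq0$, and $f(H)$ for $f\in C_c^\infty(\R)$ have bounded commutators with $Y$. For each such operator $K$, the operator $\jY K\jY^{-1}$ is bounded.

\subsection{Local properties}\label{local}

If $\Omega\subset\R^2$ is bounded, then $\one_\Omega(H-z)^{-1}$ is Hilbert-Schmidt. Indeed, by interior elliptic regularity $(H-z)^{-1}$ is bounded from $L^2(\R^2)$ to the Sobolev space $H^2$ of any disc, and the embedding of this space in $L^2$ is Hilbert-Schmidt.

We also need the unique continuation theorem \cite[\S 17.2]{H}. An $L^2_{loc}$ solution of the differential equation $(H-E)\psi=0$ on a connected open set belongs to $H^2_{loc}$, hence is continuous. If it vanishes on a nonempty open subset, it vanishes identically.

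\begin{lemma}\label{cyclic}
Let $O\subset\R^2$ be open and nonempty. If $\one_O\,g(H)f=0$ for every bounded Borel function $g$, then $f=0$.
\end{lemma}

\begin{proof}
We may assume that the spectral measure $\mu$ of $f$ has bounded support. For every disc $\Omega$ the map $g\mapsto\one_\Omega\, g(H)f$ is Hilbert-Schmidt on $L^2(\mu)$, so it has a square integrable kernel. These kernels define functions $\psi_E\in L^2_{loc}(\R^2)$ with $g(H)f=\int g(E)\psi_E\,d\mu(E)$. For $\zeta\in C_c^\infty(\R^2)$ and bounded $g$,
\[
\int g(E)\langle(H-E)\zeta,\psi_E\rangle\,d\mu(E)=\langle H\zeta,g(H)f\rangle-\langle\zeta,Hg(H)f\rangle=0 .
\]
Letting $\zeta$ run through a countable dense family, we see that $(H-E)\psi_E=0$ for $\mu$-almost every $E$. By hypothesis $\psi_E=0$ on $O$ for $\mu$-almost every $E$. Thus $\psi_E=0$ and $f=0$.
\end{proof}

\section{Asymptotic behavior of the high Landau bands}

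We use the classical bounds \cite[Ch. 1]{T}
\begin{equation}\label{herm}
\|h_n\|_\infty^2\le C\langle n\rangle^{-1/6},\qquad \int\xi^4h_n(\xi)^2\,d\xi\le C\langle n\rangle^2 .
\end{equation}
For $k\in\R^2$, $t=|k|^2/2$ and $d\ge0$ we also have \cite[\S 1.3]{T}
\[
\big|\langle h_n,e^{i(k_1\xi+k_2\eta)}h_{n+d}\rangle\big|=\Big(\frac{n!}{(n+d)!}\Big)^{1/2}t^{d/2}e^{-t/2}\,|L_n^{(d)}(t)| .
\]
By Fej\'er's formula \cite[Theorem 8.22.1]{Sz}, the Laguerre polynomials satisfy $L_n^{(d)}(t)=O(n^{d/2-1/4})$ for fixed $t>0$ and $d$. Therefore
\begin{equation}\label{lag}
\big\|P_n\,e^{i(k_1\xi+k_2\eta)}P_{n'}\big\|=O(n^{-1/4})\qquad\mbox{for fixed $k\ne0$ and fixed $n-n'$.}
\end{equation}
This is the stationary phase decay of a plane wave averaged over an orbit of radius $\sqrt{2n}$.

Fix $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. For an integer $L\ge1$ we set
\[
\Phi=\Phi_L:=\chi(H_0/L)=\bigoplus_n\chi_n(X)\otimes P_n,\qquad \chi_n(X)=\chi\big(F(X-X_n)/L\big).
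\]
In this section and the next one, constants may depend on $F$, $L$ and $\varrho$.

\begin{lemma}\label{strip}
If $D$ is a disc of radius $\varrho$ centred at $(x_0,y_0)$, then
\[
\|\one_D\Phi\|^2\le C\langle x_0\rangle^{-1/6},\qquad \|\one_D\Phi\|_2^2\le C\langle x_0\rangle .
\]
\end{lemma}

\begin{proof}
For the first bound we may take $|x_0|$ large. We replace $D$ by the strip $|x-x_0|\le\varrho$, whose indicator function commutes with $X$. This gives
\[
\|\one_D\Phi\|^2\le\sup_X\sum_{n:\ \chi_n(X)\neq0}\ \int_{|X+\xi-x_0|\le\varrho}h_n(\xi)^2\,d\xi .
\]
The sum has at most $2L+1$ terms, and $2n=F|X|+O(1)$ in each of them. If $|X|\ge|x_0|/2$, we use the first bound in (\ref{herm}). Otherwise $n\le C|x_0|$ and $|\xi|\ge|x_0|/4$, so the integral is $O(x_0^{-2})$ by the second one.

Next,
\[
\|\one_D\Phi\|_2^2=\frac1{2\pi}\int_D\Big[\sum_n\int\chi_n(X)^2h_n(x-X)^2\,dX\Big]dx\,dy .
\]
Each term of the sum is at most $1$. If $n\ge C\langle x_0\rangle$ with $C$ large, then $|x-X|\ge n/F$ on the support of $\chi_n$, and the term is $O(n^{-2})$ by (\ref{herm}).
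\end{proof}

\begin{lemma}\label{region}
Let $N>0$ and $\Omega_N=\{|x|\le N\}\cup\{|y|\ge x^2/2\}$. Then $\one_{\Omega_N}\Phi\jY^{-1}$ is Hilbert-Schmidt.
\end{lemma}

\begin{proof}
Let $b_n=\chi_n(X)\jY^{-1}$, and define a measure on $\R^2$ by $\mu_n(\Omega)=\|\one_\Omega(b_n\otimes P_n)\|_2^2$. We must show that $\sum_n\mu_n(\Omega_N)<\infty$.

In the spectral representation of $Y$, the kernel of $b_n$ has modulus $|\kappa(Y-Y')|\langle Y'\rangle^{-1}$, where $\kappa$ is a Schwartz function independent of $n$. So $\mu_n$ has finite mass, independent of $n$. Since $y=Y+\eta$, the $y$-marginal of $\mu_n$ is the convolution of $h_n^2$ with a density bounded by $C\jY^{-2}$. Since $x=X+\xi$, the $x$-marginal is the convolution of $h_n^2$ with a measure carried by $|X-X_n|\le2L/F$. Recalling that $X_n\le-2n/F$, we get from (\ref{herm})
\[
\mu_n\{|x|\le n/F\}=O(n^{-2}),\qquad \mu_n\{|y|\ge n^2/(2F^2)\}=O(n^{-2}).
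\]
These two sets cover $\Omega_N$ as soon as $n\ge FN$.
\end{proof}

\section{The coupling term between two energy cut-offs}

The force $V_x$ may be much larger than $F$. What matters is its size between two functions of $H_0$.

\begin{definition}\label{adm}
We call $V\in C_b^3$ \emph{admissible} if for every integer $L\ge1$ and every $\varepsilon>0$ there are bounded self-adjoint operators $K_1$ and $K_2$ such that
\[
\Phi_LV_x\Phi_L=K_1+K_2,\qquad \|K_1\|\le\varepsilon,\qquad \jY^{-1}K_2\jY^{-1}\mbox{ is trace class.}
\]
\end{definition}

Admissible potentials form a real vector space. By \S\ref{local}, it contains all compactly supported elements of $C_b^3$.

\begin{theorem}\label{T3}
Under the hypotheses of Theorem \ref{T1}, the potential (\ref{V}) is almost surely admissible.
\end{theorem}

\begin{proof}
The mean $\E V$ is almost periodic and belongs to $C_b^3$. We treat it and $V-\E V$ separately. There are countably many values of $L$, so we may fix one.

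Let first $U\in C_b^3$ be almost periodic. Its difference quotients in $x$ converge uniformly to $U_x$. Hence $U_x$ is a uniform limit of real trigonometric polynomials without constant term, and it is enough to decompose $\Phi e^{ik\cdot r}\Phi$ for $k\ne0$ and to take self-adjoint parts at the end. The $(n,n')$ block of this operator is
\[
\chi_n(X)\,e^{i(k_1X+k_2Y)}\chi_{n'}(X)\ \otimes\ P_n\,e^{i(k_1\xi+k_2\eta)}P_{n'} .
\]
As $e^{ik_2Y}$ translates $X$ by $k_2$, the block vanishes unless $2|n-n'|\le4L+F|k_2|$. By (\ref{lag}), the blocks with $n,n'\ge N$ form an operator of norm $O(N^{-1/4})$. Finitely many blocks remain. Each of them becomes trace class when multiplied by $\jY^{-1}$ on both sides, because $\chi_n(X)\jY^{-1}$ is Hilbert-Schmidt. Thus $U$ is admissible.

We turn to the fluctuation. Write $\partial_x(V-\E V)=\sum_jf_j$, where $f_j(r)=\partial_x(v_j-\E v_j)(r-j)$. The $f_j$ are independent, centred and uniformly bounded, and $f_j$ is supported in the disc $D_j$ of radius $\varrho$ around $j$. Let $Z_j=\Phi f_j\Phi$ and
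\[
\Delta_p=\{j\in\Lambda:\ 2^p\le|j_1|<2^{p+1},\ |j_2|\le j_1^2\},\qquad p\ge0 .
\]
This set has $O(2^{3p})$ elements. For $j\in\Delta_p$, Lemma \ref{strip} gives
\[
Z_j^2\le\|\one_{D_j}\Phi\|^2\,\Phi f_j^2\Phi\le C2^{-p/6}\,\Phi\one_{D_j}\Phi .
\]
The discs have bounded overlap. So, by the same lemma, $\Theta_p=\sum_{j\in\Delta_p}Z_j^2$ satisfies
\[
\|\Theta_p\|\le C2^{-p/6},\qquad \Tr\Theta_p\le C2^{4p}.
\]

The noncommutative Khintchine inequality \cite{LP}, combined with symmetrization, states the following. For finitely many independent, centred, self-adjoint random operators $Z_j$ in the Schatten class of order $2q$, $q\in\N$, one has $\E\Tr(\sum Z_j)^{2q}\le C_q\,\E\Tr(\sum Z_j^2)^q$. With $q=31$ we find
\[
\E\Big\|\sum_{j\in\Delta_p}Z_j\Big\|^{62}\le C\,\E\big(\|\Theta_p\|^{30}\Tr\Theta_p\big)\le C2^{-p}.
\]
Hence $\sum_p\|\sum_{j\in\Delta_p}Z_j\|$ has finite expectation and is almost surely finite.

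On this event, given $\varepsilon$, we choose $p_0$ such that $K_1=\sum_{p\ge p_0}\sum_{j\in\Delta_p}Z_j$ has norm at most $\varepsilon$. The other sites satisfy $|j_1|<2^{p_0}$ or $|j_2|>j_1^2$. The sum $f$ of the corresponding $f_j$ is therefore a bounded function supported in $\Omega_N$ for some $N$. By Lemma \ref{region}, $K_2=\Phi f\Phi$ has the required property.
\end{proof}

We shall also need the estimate in resolvent form.

\begin{lemma}\label{two}
If $V$ is admissible and $\Im z\ne0$, then the operator
\[
\jY^{-1}(H-z)^{-1}V_x(H-z)^{-1}\jY^{-1}
\]
is compact.
\end{lemma}

\begin{proof}
By Definition \ref{adm}, $\jY^{-1}\Phi_LV_x\Phi_L\jY^{-1}$ is compact. Let $R=(H_0-z)^{-1}$. Since $\jY R\jY^{-1}$ and $\jY R^*\jY^{-1}$ are bounded, $\jY^{-1}R\Phi_LV_x\Phi_LR\jY^{-1}$ is compact too. As $L\to\infty$ it converges in norm to $\jY^{-1}RV_xR\jY^{-1}$. Finally
\[
(H-z)^{-1}\jY^{-1}=R\jY^{-1}\cdot\jY\big(1-V(H-z)^{-1}\big)\jY^{-1},
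\]
where the last factor is bounded. The adjoint of this identity, at $\bar z$, takes care of the resolvent on the left.
\end{proof}

\section{The commutator inequality}

For $\ell\ge1$ we set
\[
A=g(Y):=\arctan(Y/\ell),\qquad w=\ell^{1/2}(Y-i\ell)^{-1}.
\]
Then $\|A\|=\pi/2$, $w^*w=g'(Y)$ and $i[H_0,A]=Fw^*w$. The bounded operator $i[H,A]$ is a smoothed current through the line $Y=0$. In Appendix \ref{AppA} we show that
\begin{equation}\label{exp}
\big|\langle\psi,i[V,A]\psi\rangle-\langle w\psi,V_xw\psi\rangle\big|\le\frac{C}{\ell}\,\|w\psi\|^2,\qquad\psi\in L^2(\R^2),
\end{equation}
where $C$ depends only on $\|V\|_{C_b^3}$.

\begin{theorem}\label{T4}
Let $V$ be admissible and let $I$ be a bounded interval. There are $\ell\ge1$ and a trace class operator $T\ge0$ such that
\begin{equation}\label{comm}
\langle\psi,i[H,A]\psi\rangle\ge\frac F2\|w\psi\|^2-\langle\psi,T\psi\rangle\qquad\mbox{for all }\psi\in\operatorname{Ran}\one_I(H).
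\end{equation}
\end{theorem}

\begin{proof}
We fix $\ell$ so large that $C/\ell\le F/6$ in (\ref{exp}). Take $f\in C_c^\infty(\R)$ with $f(t)=t$ on $I$, so that $H\psi=f(H)\psi$. Then
\[
Hw\psi=f(H)w\psi+[H-f(H),w]\psi=f(H)w\psi-(Y-i\ell)^{-1}[H-f(H),Y]\,w\psi .
\]
The last commutator is bounded, and so is $V$. Thus $\|H_0w\psi\|\le C_1\|w\psi\|$, with $C_1$ independent of $\psi$. This implies $\|(1-\Phi_L)w\psi\|\le C_1L^{-1}\|w\psi\|$, and so
\[
\big|\langle w\psi,(V_x-\Phi_LV_x\Phi_L)w\psi\rangle\big|\le2C_1L^{-1}\|V_x\|_\infty\|w\psi\|^2\le\frac F6\|w\psi\|^2
\]
for $L$ large enough. We apply Definition \ref{adm} with this $L$ and with $\varepsilon=F/6$. The operator $T=|w^*K_2w|$ is trace class, and the three errors add up to $\frac F2\|w\psi\|^2$. This proves (\ref{comm}).
\end{proof}

\section{Spectral multiplicity and proof of Theorem \ref{T1}}

In this section $V$ is any admissible potential, $I$ is a bounded open interval, and $\ell$, $T$ are given by Theorem \ref{T4}. We prove (i)--(iii) for such a $V$. By Theorem \ref{T3}, this gives Theorem \ref{T1}.

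\subsection{Upper and lower bounds}

The upper bound is a version of the Berger-Shaw inequality.

\begin{lemma}\label{trace}
Let $Q\le\one_I(H)$ be an orthogonal projection commuting with $H$, and let $m_Q$ be the absolutely continuous multiplicity of $H$ on $\operatorname{Ran}Q$. Then
\begin{equation}\label{BS}
\frac F2\|wQ\|_2^2\le\Tr(QT)+\frac\pi2\int m_Q(E)\,dE .
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\operatorname{Ran}Q$ is cyclic, with spectrum in an interval $J$. The orthonormal polynomials give a basis $e_0,e_1,\dots$ in which $H$ is a Jacobi matrix, with off-diagonal entries $0\le a_n\le|J|/2$. If the basis is finite, the last $a_n$ is zero. We have $\langle e_n,i[H,A]e_n\rangle=-2\Im\langle He_n,Ae_n\rangle$, and the sum over $n$ telescopes:
\[
\sum_{n=0}^N\langle e_n,i[H,A]e_n\rangle=-2a_N\Im\langle e_{N+1},Ae_N\rangle\le\frac\pi2|J| .
\]
Together with (\ref{comm}) this gives (\ref{BS}) with $|J|$ in place of the integral.

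The quantities $\|wQ\|_2^2$ and $\Tr(QT)$ are additive under orthogonal sums. If $\operatorname{Ran}Q$ is cyclic with spectrum in a compact set $K$, we cover $K$ by finitely many disjoint intervals of total length close to $|K|$. We obtain the bound with $|K|$ in place of the integral.

In general, $\operatorname{Ran}Q$ is a countable orthogonal sum of such subspaces, with $\sum|K|\le\int m_Q$. Indeed, a singular measure is carried by countably many disjoint compact null sets. The absolutely continuous part is $\bigoplus_{k\ge1}L^2(\{m_Q\ge k\},dE)$, and each of these sets is, up to a null set, a countable disjoint union of compact sets. Summing the bounds we get (\ref{BS}).
\end{proof}

The lower bound says that the high bands are present at every energy.

\begin{lemma}\label{lower}
There is $c>0$ such that, for every open interval $J$ with $|J|\le1$ and every compact operator $K$,
\[
\|w\one_J(H)-K\|^2\ge c|J| .
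\]
\end{lemma}

\begin{proof}
Fix $\theta\in C_c^\infty(\R)$ of unit $L^2$ norm, and let $\varphi_n=\theta(X-X_n)h_n(\xi)$. By (\ref{bands}), $\|H\varphi_n\|\le C_0$ for all $n$. The vectors $\jY\varphi_n$ are mutually orthogonal and have the same norm, so they tend weakly to zero.

Let $\nu_n^s$ be the spectral measure of $H-Fs$ in the state $e^{isY}\varphi_n$. By (\ref{shift}) it is the spectral measure of $H_0+V(x+s,y)$ in the state $\varphi_n$. Hence, for $\Im z\neq0$,
\[
\frac d{ds}\int\frac{d\nu_n^s(E)}{E-z}=-\big\langle e^{isY}\varphi_n,(H-Fs-z)^{-1}V_x(H-Fs-z)^{-1}e^{isY}\varphi_n\big\rangle .
\]
The right side is bounded uniformly in $s$ and $n$. By Lemma \ref{two} it tends to zero for each $s$. Along a subsequence, $\nu_n^0$ converges weakly to a probability measure $\nu$ with $\nu([-2C_0,2C_0])\ge3/4$. Integrating in $s$, we see that $\nu_n^s\to\nu$ along the same subsequence, for every $s$.

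By averaging over the translates of $J$ that meet $[-2C_0,2C_0]$, we find $s$ with
\[
\nu(J-Fs)\ge c_0|J|,\qquad c_0=\frac{3}{4(4C_0+1)} .
\]
Let $\zeta_n=\ell^{-1/2}(Y+i\ell)e^{isY}\varphi_n$. These vectors tend weakly to zero, and their norm does not depend on $n$ or $s$. Since $J$ is open, along the subsequence
\[
\liminf\|(\one_J(H)w^*-K^*)\zeta_n\|^2=\liminf\nu_n^s(J-Fs)\ge c_0|J| . \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Suppose that (i) fails. Then, for a suitable $I$, the function $m$ is bounded on a Borel set $S\subset I$ with $|S|>0$. By Lemma \ref{trace}, $w\one_S(H)$ is Hilbert-Schmidt.

The finite measure $\tau(\Delta)=\Tr(\one_{\Delta\setminus S}(H)T)$ gives no mass to $S$. By the Lebesgue differentiation theorem there is $E_0\in S$ such that
\[
\tau(J)=o(|J|),\qquad|J\setminus S|=o(|J|)
\]
for the open intervals $J$ centred at $E_0$, as $|J|\to0$. Let $\psi$ be a unit vector in the range of $\one_{J\setminus S}(H)$, and let $Q$ project on the cyclic subspace that it generates. Then $m_Q\le\one_{J\setminus S}$, and Lemma \ref{trace} gives
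\[
\frac F2\|w\psi\|^2\le\tau(J)+\frac\pi2|J\setminus S| .
\]
Thus $\|w\one_J(H)-w\one_{J\cap S}(H)\|^2=o(|J|)$, while $w\one_{J\cap S}(H)$ is compact. This contradicts Lemma \ref{lower} and proves (i).

For (ii) we may assume, by density, that $\psi\in\operatorname{Ran}\one_I(H)$ and that its spectral measure has a density bounded by some $M$. Let $\psi_t=e^{-itH}\psi$. Plancherel's theorem gives $\int|\langle f,\psi_t\rangle|^2dt\le2\pi M\|f\|^2$ for every $f$. Since $\frac d{dt}\langle\psi_t,A\psi_t\rangle=\langle\psi_t,i[H,A]\psi_t\rangle$, integration of (\ref{comm}) yields
\[
\frac F2\int_\R\|w\psi_t\|^2\,dt\le\pi+2\pi M\Tr T .
\]
The integrand is uniformly continuous, so it tends to zero. This proves (ii).

Finally, (iii) is Lemma \ref{trace} with $Q=P_s\one_I(H)$. \qed

\section{Random perturbations and proof of Theorem \ref{T2}}

We condition on all the $v_j$ with $j\ne0$ and write
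\[
H=H'+W_{t,\omega},\qquad W_{t,\omega}=tu_0+\sum_{k\ge1}\omega_ku_k ,
\]
where $t=\omega_{0,0}$ and $\omega=(\omega_{0,k})_{k\ge1}$. The map $(t,\omega)\mapsto W_{t,\omega}$ is continuous from the product topology to $L^\infty$. The potential of $H'$ is almost surely admissible, by Theorem \ref{T3} and the remark after Definition \ref{adm}. So by \S 7 we may assume that $H'$ is a fixed operator whose absolutely continuous multiplicity is infinite almost everywhere.

\subsection{Boundary values of the resolvent}

Let $D$ be the disc $|r|<\varrho+1$. The operators $G(z)=\one_D(H'-z)^{-1}\one_D$ are compact on $L^2(D)$. We recall two facts from stationary scattering theory \cite[\S 6.1]{Y}, which apply because $\one_D(H'-i)^{-1}$ is Hilbert-Schmidt. For almost every $E$:
\begin{itemize}
\item[-] the norm limit $G(E)=\lim_{\varepsilon\downarrow0}G(E+i\varepsilon)$ exists;
\item[-] $\Im G(E)=\pi\Gamma(E)^*\Gamma(E)$, where $\Gamma(E)f$ is the value at $E$ of the absolutely continuous component of $f\in L^2(D)$, in a direct integral that diagonalizes $H'$.
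\end{itemize}
The range of $\Gamma(E)$ is dense in the fibre for almost every $E$. Otherwise a measurable section orthogonal to these ranges would contradict Lemma \ref{cyclic}. Hence there is a Borel set $\mathcal E\subset\R$ of full measure on which $G(E)$ exists and $\Im G(E)\ge0$ has infinite rank.

Fix $E\in\mathcal E$ and write $G=G(E)$. For $W=W_{t,\omega}$ we introduce the space of scattering solutions
\[
\mathcal S_W=\{\varphi\in L^2(D):\ (1+G^*W)\varphi\in\operatorname{Ran}\Im G\}.
\]
It has infinite dimension, because the range of $1+G^*W$ has finite codimension. In the sense of distributions on $D$ we have $(H'-E)Gf=(H'-E)G^*f=f$. So every $\varphi\in\mathcal S_W$ solves $(H'+W-E)\varphi=0$ in $D$.

\begin{lemma}\label{golden}
Let $W$ and $\tilde W$ be two potentials of the form $W_{t,\omega}$, and let $(1+G\tilde W)\psi=0$. Then $\psi\in\mathcal S_{\tilde W}$, and
\[
\langle\varphi,(\tilde W-W)\psi\rangle=0\qquad\mbox{for all }\varphi\in\mathcal S_W .
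\]
\end{lemma}

\begin{proof}
Let $f=\tilde W\psi$, so that $Gf=-\psi$. The number $\langle f,Gf\rangle=-\langle\tilde W\psi,\psi\rangle$ is real. Since $\Im G\ge0$, this forces $(\Im G)f=0$. Hence $G^*f=-\psi$, and $\psi\in\mathcal S_{\tilde W}$. Moreover $f$ is orthogonal to $\operatorname{Ran}\Im G$, so that
\[
0=\langle(1+G^*W)\varphi,f\rangle=\langle\varphi,\tilde W\psi\rangle-\langle W\varphi,\psi\rangle . \qedhere
\]
\end{proof}

\begin{lemma}\label{null}
For every $E\in\mathcal E$ the set
\[
\Sigma_E=\{\omega:\ 1+G(E)W_{t,\omega}\mbox{ is not invertible for some }t\in[-1,1]\}
\]
has probability zero.
\end{lemma}

\begin{proof}
Let $O_1,O_2,\dots$ be the closed balls of $\R\times L^2(D)$ with rational radius and with centre in a countable dense set. Let $C_i$ be the set of those $\omega$ for which there is $(t,\psi)\in O_i$ with
\begin{equation}\label{ker}
|t|\le1,\qquad\|\psi\|=1,\qquad\psi=-GW_{t,\omega}\psi .
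\end{equation}
Since $G$ is compact, $C_i$ is closed and $\Sigma_E=\bigcup_iC_i$.

For $k\ge1$, let $N_{i,k}$ be the set of points of $C_i$ that are isolated in $C_i$ along the line on which only $\omega_k$ varies. This is a Borel set, and it meets each such line in countably many points. The variable $\omega_k$ is independent of the others and has no atoms, so $N_{i,k}$ has probability zero. We claim that the sets $N_{i,k}$ cover $\Sigma_E$.

Suppose that $\omega\in\Sigma_E$ belongs to none of them. Choose $(t,\psi)$ as in (\ref{ker}), let $W=W_{t,\omega}$, and fix $k\ge1$. Using balls $O_i$ that shrink to $(t,\psi)$, we find $s_n\to0$ with $s_n\ne0$, and $(t_n,\psi_n)\to(t,\psi)$, such that
\[
(1+GW_n)\psi_n=0,\qquad W_n=W+(t_n-t)u_0+s_nu_k .
\]
Along a subsequence, the direction of $(t_n-t,s_n)$ converges to a unit vector $(\alpha_k,\beta_k)$. Lemma \ref{golden} with $\tilde W=W_n$ gives in the limit
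\begin{equation}\label{FGR}
\alpha_k\langle\varphi,u_0\psi\rangle+\beta_k\langle\varphi,u_k\psi\rangle=0\qquad\mbox{for all }\varphi\in\mathcal S_W .
\end{equation}
We have $\psi\in\mathcal S_W$, and $\langle\psi,u_0\psi\rangle>0$ by unique continuation. Taking $\varphi=\psi$ we see that $\beta_k\ne0$.

Since $\dim\mathcal S_W\ge2$, there is a nonzero $\varphi\in\mathcal S_W$ with $\langle\varphi,u_0\psi\rangle=0$. By (\ref{FGR}), $\int u_k\,\bar\varphi\psi\,dr=0$ for all $k\ge0$. The function $\bar\varphi\psi$ is continuous on $|r|\le\varrho$, so by hypothesis (a) it vanishes on $D'$. Hence $\varphi$ or $\psi$ vanishes on a nonempty open set. Both are nonzero solutions in $D$, and this contradicts unique continuation.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

The set of pairs $(E,\omega)$ with $E\in\mathcal E$ and $\omega\in\Sigma_E$ is Borel, because $E\mapsto G(E)$ is a Borel map and the condition defining $\Sigma_E$ is closed in $(G,\omega)$. By Lemma \ref{null} and Fubini's theorem, for almost every $\omega$ the set
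\[
\mathcal N=(\R\setminus\mathcal E)\cup\{E\in\mathcal E:\ \omega\in\Sigma_E\}
\]
has Lebesgue measure zero. We fix such an $\omega$. Note that $\mathcal N$ does not depend on $t$.

Let $H_t=H'+W_{t,\omega}$, $|t|\le1$. By the resolvent identity,
\[
\one_D(H_t-z)^{-1}\one_D=\big(1+G(z)W_{t,\omega}\big)^{-1}G(z).
\]
For $E\notin\mathcal N$ this has a finite limit at $z=E+i0$. The singular part of a finite positive measure is carried by the points where its Poisson integral tends to infinity. So $P_s\one_{\R\setminus\mathcal N}(H_t)$ annihilates $L^2(D)$, and it is zero by Lemma \ref{cyclic}. In other words, $P_s\le\one_{\mathcal N}(H_t)$ for every $t$.

We conclude by spectral averaging \cite[\S 4]{CH1}. If $K$ is self-adjoint, $u\ge0$ is bounded and $|\mathcal N|=0$, then
\[
u^{1/2}\,\one_{\mathcal N}(K+tu)\,u^{1/2}=0\qquad\mbox{for Lebesgue almost every }t .
\]
We take $u=u_0$. For almost every $t$, all the vectors in the range of $\one_{\mathcal N}(H_t)$ vanish on the open set $\{u_0>0\}$. Lemma \ref{cyclic} gives $\one_{\mathcal N}(H_t)=0$, and so $P_s=0$. The law of $t$ is absolutely continuous, and $t$ is independent of all the other variables. Hence $P_s=0$ almost surely. \qed

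\appendix

\section{Derivation of (\ref{exp})}\label{AppA}

Let $R_t=(Y-it)^{-1}$. From $\arctan(Y/\ell)=\int_\ell^\infty Y(Y^2+t^2)^{-1}dt$ we get
\[
g(Y)=\frac12\int_{|t|>\ell}R_t\,dt,\qquad g'(Y)=-\frac12\int_{|t|>\ell}R_t^2\,dt,\qquad g''(Y)=\int_{|t|>\ell}R_t^3\,dt .
\]
The first integral is the strong limit of its symmetric truncations, which are uniformly bounded. For $U=V,V_x,V_{xx}$ we have $i[U,R_t]=-R_tU_xR_t$, that is, $R_tU=UR_t-iR_tU_xR_t$. Using this three times,
\[
i[V,R_t]=-V_xR_t^2+iV_{xx}R_t^3+R_tV_{xxx}R_t^3 ,
\]
and therefore
\[
i[V,A]=V_x\,g'(Y)+\frac i2V_{xx}\,g''(Y)+\frac12\int_{|t|>\ell}R_tV_{xxx}R_t^3\,dt .
\]

For $U=V_x,V_{xx}$ the same rule gives $Uw^*=w^*(U+iU_xR_{-\ell})$, and $\|R_{-\ell}\|=1/\ell$. Thus the first term equals $w^*(V_x+O(1/\ell))w$. Since $|g''|\le g'/\ell$, the second term equals $w^*O(1/\ell)w$. For the third one, $\|R_{\pm t}\psi\|\le\ell^{-1/2}\|w\psi\|$ when $|t|\ge\ell$, so its quadratic form is bounded by
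\[
\frac12\|V_{xxx}\|_\infty\,\ell^{-1}\|w\psi\|^2\int_{|t|>\ell}\frac{dt}{t^2}=\|V_{xxx}\|_\infty\,\ell^{-2}\|w\psi\|^2 .
\]
This proves (\ref{exp}).

\end{document}
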